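\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\A}{\mathcal A}
\newcommand{\f}{\mathbf f}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\II}{\mathbb I}
\newcommand{\VV}{\mathbb V}
\newcommand{\one}{\mathbf 1}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\ba}{\mathbf a}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sL}{\mathsf L}
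\newcommand{\sM}{\mathsf M}
\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\tD}{\widetilde\Delta}
\newcommand{\tN}{\widetilde\nabla}
\newcommand{\ld}{\lambda}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\fS}{\mathfrak S}
\newcommand{\pr}[1]{\langle #1\rangle}

\title[Categorification of half quantum supergroups]{Categorification of half quantum supergroups of basic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct monoidal dg categories which categorify the positive halves of the quantum supergroups of types $\gl(m|n)$, $\osp(M|2n)$ with $M\geq2$, $F(4)$, $G(3)$ and $D(2,1;\alpha)$ with $\alpha\in\mathbb Q_{>0}$. They are obtained by gluing two Khovanov-Lauda-Rouquier algebras along the odd simple root by means of Koszul duality. For $\gl(m|n)$ this solves, over $\mathbb Z[v,v^{-1}]$, a problem left open by Khovanov and Khovanov-Sussan. In that case the category has standard objects indexed by the upper triangular matrices with the even-odd trivial intersection property.
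\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{}
Beilinson-Lusztig-MacPherson \cite{BLM90} recovered quantum $\gl_n$ from the $q$-Schur algebras. Du-Gu \cite{DG14} did the same for quantum $\gl(m|n)$, starting from the $q$-Schur superalgebras in the form given by Du-Rui \cite{DR11}. Chen-Luo \cite{CL22} introduced the $\imath$Schur superalgebras in order to extend this program to type B, and asked for a direct link with representation theory. In these works the super structure comes from using the trivial and the sign representation of a Hecke algebra side by side. The double cosets which survive are those with the \emph{even-odd trivial intersection property}.

Behind the non-super theory stands a category. Half of a quantum group is the Grothendieck ring of Lusztig's perverse sheaves \cite{Lu93}, and of the projective modules over the Khovanov-Lauda-Rouquier (KLR) algebras \cite{KL09,KL11,Ro08}. Hill-Wang \cite{HW15} (see also \cite{KKO13}) extended this to superalgebras without isotropic simple roots. In finite type their result covers only $\osp(1|2n)$. An isotropic root gives a generator of square zero, and Khovanov \cite{Kh10} saw that this can be modelled by dg algebras. He categorified half of quantum $\gl(1|2)$, and remarked that $\gl(m|n)$ with $m,n\geq2$ would need further ideas. Khovanov-Sussan \cite{KS17} treated $\gl(m|1)$. See \cite{Ti13,Sa16} for $\gl(1|1)$, and \cite{ALR23} for a Floer-theoretic approach to the link invariants.

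Two difficulties appear when the odd node has even neighbours of opposite signs. There is a quartic Serre relation. Moreover the two sides of the Dynkin diagram have parameters $v$ and $v^{-1}$, so that positivity of gradings is lost; this also obstructs the construction of canonical bases in \cite{CHW16}. Recently Yang \cite{Ya26} realized the Schur superalgebras at $q=1$ by convolution. He announced there a joint work with L.~Luo and R.~Yang on a categorification of quantum $\gl(m|n)$ by spherical-Whittaker sheaves, which we have not seen. We know of no earlier categorification of the orthosymplectic or exceptional half quantum supergroups with an isotropic root.

\subsection{}
Let $\mathfrak g$ be one of
$$\gl(m|n),\quad \osp(M|2n)\ (M\geq2),\quad F(4),\quad G(3),\quad D(2,1;\alpha)\ (\alpha\in\mathbb Q_{>0}).$$
Let $\f$ be the positive half of its quantum supergroup for the distinguished simple system, and let $\f_\A$ be the subalgebra over $\A=\mathbb Z[v,v^{-1}]$ generated by divided powers.

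\begin{main}
There is a strict monoidal dg category whose category $\cU$ of compact modules satisfies
$$\mathbb Q(v)\otimes_\A K_0(\cU)\cong\f .$$
Induction, restriction and the Euler form give the product, the coproduct and the bilinear form of $\f$. The image of $K_0(\cU)$ in $\f$ is $\f_\A$. For $\gl(m|n)$, $\osp(M|2)$, $\osp(2|2n)$ and the exceptional types we have $K_0(\cU)\cong\f_\A$.
\end{main}

With \cite{HW15}, this covers every family of basic Lie superalgebras.

We cut the Dynkin diagram at the odd node into a head and a tail of type A, as in super duality \cite{CLW11}, and regard the odd node as an even node of both pieces. In a weight containing the odd simple root $k$ times, the Hecke category of $\fS_k$ acts on bimodules over each of the two KLR algebras. We form their tensor product over the Hecke category, with one action twisted by Koszul duality. This twist lifts the automorphism of the Hecke algebra which exchanges the trivial and the sign representation. It yields a single isomorphism (Proposition~\ref{prop:sign}), from which follow the square zero relation, the quartic relation and the even-odd trivial intersection property.

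The paper is organized as follows. Section~2 collects the results that we quote. Section~3 gives a chain level form of monoidal Koszul duality. In Section~4 we construct the dg category and prove a basis theorem. The Grothendieck ring is determined in Section~5. The final section treats the integral form for $\gl(m|n)$.

\subsection{}
Several questions remain. Our morphism complexes are given by a bar construction, and a presentation by generators and relations would be desirable. For $\osp(M|2n)$ with $M\geq3$ and $n\geq2$ we do not know whether $K_0(\cU)$ has torsion. We do not treat other simple systems, nor the whole quantum supergroup. It would also be interesting to combine the gluing with the Hecke category of type B, so as to categorify the $\imath$Schur superalgebras of \cite{CL22}.

\subsection*{Notational convention}
We work over a field $\Bbbk$ of characteristic $0$. All spaces have an internal and a cohomological grading, and signs refer to the latter. The shifts which raise these degrees by one are written $v$ and $t$, so $t=[-1]$. Degrees are also written as monomials in $v,t$. By $\Hom$ we mean the space or complex of maps of all degrees, and by $\Ext=\bigoplus_h\Ext^h$ the morphisms of all degrees in a triangulated category, $h$ being the cohomological degree. The \emph{hull} of a class of objects is its closure under shifts, cones and direct summands.

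\section{Quantum supergroups and Soergel bimodules}

\subsection{Cartan data with a tail}
Let $(I^+,\cdot_+)$ be a Cartan datum in the sense of \cite{Lu93} with a marked node $0$, and write $0\cdot_+0=2c$. Let $I^-=\{0,1,\dots,n-1\}$, where $n\geq1$, and let $\cdot_-$ be $c$ times the Cartan matrix of type $A_n$. Put $I=I^+\cup I^-$, where $I^+\cap I^-=\{0\}$. Extend both forms by zero and set
$$i\cdot j=i\cdot_+j-i\cdot_-j .$$
The node $0$ is odd and the other nodes are even. We call $J=\{1,\dots,n-1\}$ the \emph{tail}. The distinguished simple systems arise as follows, and we assume that we are in one of these cases.
\begin{center}
\begin{tabular}{llll}
$\mathfrak g$&$I^+$&node $0$&$n$\\ \hline
$\gl(m|n)$&$A_m$&an end node&any\\
$\osp(2m+1|2n)$, $m\geq1$&$B_{m+1}$&$\epsilon_1-\epsilon_2$&any\\
$\osp(2m|2n)$, $m\geq2$&$D_{m+1}$&$\epsilon_1-\epsilon_2$&any\\
$\osp(2|2m)$&$C_{m+1}$&$\epsilon_1-\epsilon_2$&$1$\\
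$F(4)$, $G(3)$&$F_4$, $D_4^{(3)}$&the short end node&$1$\\
$D(2,1;b/a)$&$\{i,0,j\}$&the middle node&$1$
\end{tabular}
\end{center}
In the last row $c=1$, $i\cdot i=2a$, $j\cdot j=2b$, $0\cdot i=-a$, $0\cdot j=-b$ and $i\cdot j=0$. Note that if $n\geq2$, every neighbour $i\in I^+$ of $0$ satisfies $0\cdot i=-c$. We put
$$q=v^{2c},\qquad p=q^{-1}t^2 .$$

\subsection{The algebra $\f$}
Let $'\f$ be the free $\mathbb Q(v)$-superalgebra on $\theta_i$ $(i\in I)$. Write $|x|$ for the weight and $\widehat x$ for the parity of $x$. Let $\mathbf r:{}'\f\to{}'\f\otimes{}'\f$ be the homomorphism with $\theta_i\mapsto\theta_i\otimes1+1\otimes\theta_i$, where
$$(x\otimes y)(x'\otimes y')=(-1)^{\widehat y\,\widehat{x'}}v^{-|y|\cdot|x'|}xx'\otimes yy'.$$
There is a symmetric bilinear form with $(1,1)=1$ and $(x,yz)=(\mathbf r(x),y\otimes z)$, for which distinct weights are orthogonal, $(\theta_0,\theta_0)=1$, and $(\theta_i,\theta_i)=(1-v^{i\cdot i})^{-1}$ for $i\neq0$. The algebra $\f$ is the quotient of $'\f$ by the radical. The $\A$-subalgebra $\f_\A$ is generated by $\theta_0$ and the $\theta_i^{(a)}$ with $i\neq0$. For a word $\bi$ we write $\theta_\bi$ for the corresponding monomial.

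\begin{thm}[Yamane]\label{thm:yamane}
The radical is generated by $\theta_0^2$, by the usual quantum Serre elements $\sum_{a+b=1-2i\cdot j/i\cdot i}(-1)^a\theta_i^{(a)}\theta_j\theta_i^{(b)}$ for $0\neq i\neq j$, and, if $n\geq2$, by
\begin{equation}\label{eq:quartic}
\theta_{010i}+\theta_{i010}+\theta_{0i01}+\theta_{10i0}-(v^c+v^{-c})\theta_{0i10}
\end{equation}
for the neighbours $i\in I^+$ of $0$.
\end{thm}
See \cite[Proposition~10.4.1]{Ya94} and \cite[\S2]{CHW16}, and also \cite[Theorem~3.1]{An13} for $D(2,1;\alpha)$.

\subsection{Soergel bimodules}
Fix $k\geq0$. Let $R=\Bbbk[x_1,\dots,x_k]$ and $R'=\Bbbk[y_1,\dots,y_k]$, where $\deg x_r=q$ and $\deg y_r=p$. What we say about $R$ applies to $R'$, with primes added and $q$ replaced by $p$. Tensor products of bimodules are written by juxtaposition.

For $w\in\fS_k$ let $R_w$ be $R$ with the right action twisted by $w$. Let $B_r=R\otimes_{R^{s_r}}R$, generated in degree $0$. Products of the $B_r$ are the \emph{Bott-Samelson bimodules}. The bimodule $B_r$ has left and right dual $q^{-1}B_r$. Put
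$$\sa=x_r\otimes1-1\otimes x_r,\qquad \bar\sa=x_r\otimes1-1\otimes x_{r+1},$$
and define $\sfb,\bar\sfb$ in the same way from the $y$'s. We have $\sa\bar\sa=0$ in $B_r$, and there are exact sequences
$$0\to qR\xrightarrow{\eta}B_r\xrightarrow{\bar\varepsilon}R_{s_r}\to0,\qquad
0\to qR_{s_r}\xrightarrow{\bar\eta}B_r\xrightarrow{\varepsilon}R\to0,$$
with $\eta(1)=\bar\sa$ and $\bar\eta(1)=\sa$. The Rouquier complexes
$$\Delta_r=[t^{-1}B_r\xrightarrow{\varepsilon}R],\qquad \nabla_r=[R\xrightarrow{\eta}q^{-1}tB_r]$$
are dual to each other. Up to homotopy they are mutually inverse and satisfy the braid relations \cite{Ro06}. We write $B_w,\Delta_w,\nabla_w$ for the products along a chosen reduced word of $w$.

Call a bimodule $N$ \emph{flagged} if it has an increasing filtration with $N_{\leq j}/N_{\leq j-1}=\bigoplus_{\ell(w)=j}N_w$, where $N_w$ is a direct sum of shifts of $R_w$. We use the following facts.
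\begin{itemize}
\item[(S1)] \cite[\S5]{So07} A Bott-Samelson bimodule $B$ is flagged, and it has a second filtration by shifts of the $R_w$, its $\Delta$-flag. If $w<ws_r$, then passing from $B$ to $BB_r$ replaces each factor $R_w$ or $R_{ws_r}$ by $qR_w,R_{ws_r}$ in the first filtration, and by $R_w,qR_{ws_r}$ in the second. If $N$ is flagged, then $\Hom(B,N)$ is free over $R$. It has one generator of degree $q^{j-i+\ell(w)}$ for each pair of a factor $q^iR_w$ in the $\Delta$-flag of $B$ and a factor $q^jR_w$ of $N$. In particular $\Hom(B,-)$ is exact on the filtration of $N$.
\item[(S2)] \cite[\S6]{So07} No shift of $R$ is a direct summand of a nonempty product of the $B_r$.
\item[(S3)] \cite[Theorem~1.1 and \S3]{LW14} The complex $\Hom(\Delta_u,\nabla_w)$ is acyclic for $u\neq w$. The map $\bar\varepsilon\cdots\bar\varepsilon:\nabla_w\to(q^{-1}t)^{\ell(w)}R_w$ becomes a quasi-isomorphism under every $\Hom(B,-)$.
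\end{itemize}
In \cite{So07} the bimodule $N$ is finitely generated. This makes no difference, since any flagged bimodule is a directed union of finitely generated ones spanned by lifts of bases of the $N_w$.

\begin{lem}\label{lem:eval}
If $N$ is flagged, evaluation at $1\otimes\dots\otimes1\in B_w$ gives a quasi-isomorphism $\Hom(\Delta_w,N)\to t^{\ell(w)}N_w$.
\end{lem}
\begin{proof}
Consideration of supports shows that a map $B_w\to N$ lands in $N_{\leq\ell(w)}$ and projects into $N_w$. Maps from the other terms of $\Delta_w$ land in $N_{\leq\ell(w)-1}$. So we have a chain map. By (S1) we may assume $N=R_u$. If $u\neq w$, apply (S3). If $u=w$, the only nonzero term is $\Hom(B_w,R_w)$, which is freely generated by $\bar\varepsilon\cdots\bar\varepsilon$.
\end{proof}

\subsection{KLR algebras}
Let $A^\pm$ be the KLR algebras of $I^\pm$ \cite{KL09,KL11,Ro08}, with idempotents $e(\bi)$. In type A we take the defining polynomials of adjacent nodes to be $\pm(u-u')$. The algebra $A^+$ has its usual grading as internal grading, and lies in cohomological degree $0$. In $A^-$ a dot has degree $p$ and a crossing of equal labels has degree $p^{-1}$. The two crossings of $j$ and $j+1$ have degrees $v^{-c}$ and $v^{-c}t^2$, and other crossings have degree $1$. Thus all cohomological degrees are even.

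Let $\bi,\bj$ be words in $I^+$ with $k$ zeros. Then $N=e(\bi)A^+e(\bj)$ is an $R$-bimodule, where $x_r$ is the dot on the $r$-th strand labelled $0$. In the same way $e(\bi)A^-e(\bj)$ is an $R'$-bimodule for words in $I^-$. Let $N_{\leq j}$ be the span of the diagrams with at most $j$ crossings of two $0$-strands.

\begin{lem}\label{lem:klrflag}
This filtration makes $N$ flagged, and it is compatible with composition and juxtaposition. A basis of $N_w$ consists of the products of a monomial in the dots and a reduced diagram $\psi_\sigma$, where $\sigma$ matches $\bi$ with $\bj$ and induces $w$ on the zeros.
\end{lem}
\begin{proof}
The products with arbitrary $\sigma$ form the usual basis of $N$. When a diagram is rewritten in this basis, no relation increases the number of crossings of $0$-strands. A term in which this number is unchanged induces the same permutation of the zeros. Modulo lower terms, dots slide along $0$-strands.
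\end{proof}

\section{Koszul duality}
The results of this section are a version of the monoidal Koszul duality of \cite{BY13,AMRW19}; see also \cite{HM19}. We use the curved Rouquier complexes of Gorsky-Hogancamp \cite{GH22}. Proofs are included because we need a model which is strictly compatible with two tensor products.

\subsection{Factorizations}
Let $S=R\otimes R'$ and $W=\sum_rx_ry_r$, so $\deg W=t^2$. Consider the $S$-bimodules $B\otimes N$, where $B$ is a Bott-Samelson $R$-bimodule, and $N$ is an $R'$-bimodule which is graded by powers of $p$ and free on each side. A \emph{factorization} is a finite direct sum of shifts of these by monomials in $p,t$, together with an endomorphism $d$ of degree $t$ such that $d^2(m)=Wm-mW$.

Factorizations form a monoidal dg category under $\otimes_S$, with unit $\one=S$. The tensor product over $\Bbbk$ gives an external product, under which the integers $k$ add. A map of degree $p^it^j$ is said to have \emph{level} $j$. So $y_r$, $d$ and $x_r$ have levels $0$, $1$ and $2$.

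\begin{lem}\label{lem:pert}
Let $(M,d)$ be a complex or a factorization with an auxiliary bounded grading. Suppose $d=d_0+d_1$, where $d_0^2=0$, $d_0$ raises the auxiliary degree by one, and $d_1$ does not raise it. If $(M,d_0)$ is contractible, so is $(M,d)$. Hence a closed map which does not raise the auxiliary degree is a homotopy equivalence if its leading term is one for $d_0$.
\end{lem}
\begin{proof}
Let $[d_0,h]=1$ with $h$ of auxiliary degree $-1$. Then $[d,h]=1+[d_1,h]$ is null-homotopic, and it is invertible because $[d_1,h]$ is nilpotent. For the last statement apply this to the cone.
\end{proof}

\subsection{Free resolutions}
Call a factorization \emph{free} if all its $N$ are free bimodules. For $k=1$ let
$$\II=R\otimes(R'\otimes R')\otimes\Lambda[\vartheta],\qquad d=(y\otimes1-1\otimes y)\partial_\vartheta+x\vartheta,\qquad\deg\vartheta=pt^{-1}.$$
Multiplication gives a closed map $\II\to\one$. In general let $\II_r$ be the external product of this object in position $r$ with units elsewhere, and put $\II=\II_1\cdots\II_k$. Then $\II M$ and $M\II$ are free for every $M$.

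A closed map $g$ is a \emph{weak equivalence} if $\Hom(P,g)$ is a quasi-isomorphism for all free $P$. The maps $\II_rM\to M$ and $M\II_r\to M$ are weak equivalences. Indeed Lemma~\ref{lem:pert} applies, with $d_0$ the differential of the Koszul resolution of the diagonal. So $g$ is a weak equivalence if and only if $\II g$, or equivalently $g\II$, is a homotopy equivalence. Hence weak equivalences are stable under tensor products. Inverting them gives a monoidal triangulated category $\mathsf D$, with
$$\Ext_{\mathsf D}(M,M')=H\,\Hom(\II M,M').$$

\subsection{Standard and tilting objects}
On $B_r\otimes B'_r$ the operator $m\mapsto Wm-mW$ equals $\sa\bar\sfb+\bar\sa\sfb$. It therefore equals $\bar\sa\sfb$ on $R\otimes B'_r$ and on $B_r\otimes R'_{s_r}$. So the following are factorizations:
\begin{align*}
\tD_r&=\Delta_r\otimes R'_{s_r},& d&=\varepsilon+\sfb\eta,\\
\tN_r&=\nabla_r\otimes R'_{s_r},& d&=\eta+\sfb\varepsilon,\\
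T_r&=(R\otimes B'_r)\oplus pt^{-1}(B_r\otimes R'_{s_r}),& d&=\eta\otimes\bar\varepsilon'+\varepsilon\otimes\bar\eta'.
\end{align*}
The two exact sequences for $B_r'$ give exact sequences
\begin{equation}\label{eq:ses}
0\to p\one\to T_r\to\tN_r\to0,\qquad 0\to p\tD_r\to T_r\to\one\to0 .
\end{equation}
They stay exact under $\Hom(P,-)$ for free $P$, so they give triangles in $\mathsf D$. The composite $\phi_r:p\tD_r\to T_r\to\tN_r$ is the identity on the term $B_r$, and is $\sfb$ on the term $R$. Define $\tD_w$, $\tN_w$ and $\phi_w$ by products along a reduced word. On such products we use the cohomological degree in the Rouquier complex as auxiliary grading, and call it the \emph{Rouquier degree}.

\begin{lem}\label{lem:std}
\begin{enumerate}
\item Up to homotopy, $\tD_r$ and $\tN_r$ are mutually inverse and satisfy the braid relations.
\item $\Ext_{\mathsf D}(\tD_u,\tN_w)$ is zero if $u\neq w$, and is free over $R'$ on $\phi_w$ if $u=w$.
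\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $C\simeq C'$ be the Rouquier complexes on the two sides of a relation. The morphism complex between their curved versions is $\Hom(C,C')\otimes R'$. Its $d_0$-cohomology is $S$, in Rouquier degree $0$, because $C$ is invertible. The map $d_1$ has Rouquier degree $-1$. Hence an equivalence $g_0:C\to C'$ extends step by step to a closed map $g_0+g_{-2}+\cdots$. Apply Lemma~\ref{lem:pert}.

(2) For $d_0$, the complex $\Hom(\II\tD_u,\tN_w)$ is a direct sum of copies of $\Hom(\Delta_u,\nabla_w)$. So it is acyclic if $u\neq w$. If $u=w$, then by (S3) the cohomology of $\Hom(\Delta_w,\nabla_w)$ is freely generated by the identity of $B_w$, which is the leading term of $\phi_w$. So $-\otimes\phi_w:\Hom(\II,\one)\to\Hom(\II\tD_w,\tN_w)$ is a quasi-isomorphism. The source is the Koszul complex of $x_1,\dots,x_k$ over $S$, and its cohomology is $R'$.
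\end{proof}

\subsection{The functor $\VV$}
Delete from a factorization all summands $B\otimes N$ with $B$ a nonempty product, and set $x_1=\dots=x_k=0$. By (S2) this is a monoidal dg functor to complexes of $R'$-bimodules. It sends products of the $\II_r,T_r,\tD_r,\tN_r$ to complexes in levels $\leq0$. For such a product $M$ let $\VV M$ be the cohomology in level $0$. Then $\VV$ respects both tensor products, and
$$\VV\II_r=R',\qquad\VV T_r=B'_r,\qquad\VV\tD_r=\VV\tN_r=R'_{s_r}.$$
Products of the $T_r$ and $\II_r$ will be called \emph{tilting}.

\begin{prop}\label{prop:struktur}
Let $T$ be tilting, and let $M$ be tilting or equal to $\tN_w$. Then $\Ext_{\mathsf D}(T,M)$ lies in level $0$, and $\VV$ maps it isomorphically onto $\Hom(\VV T,\VV M)$.
\end{prop}
\begin{proof}
We may omit the factors $\II_r$. Let $w<ws_r$. By \eqref{eq:ses} and Lemma~\ref{lem:std}(1), both $\tD_wT_r$ and $\tD_{ws_r}T_r$ are extensions of $\tD_w$ and $p\tD_{ws_r}$. Likewise both $\tN_wT_r$ and $\tN_{ws_r}T_r$ are extensions of $p\tN_w$ and $\tN_{ws_r}$. So $T$ is an iterated extension of objects $p^i\tD_u$, and $M$ of objects $p^j\tN_w$, with the multiplicities that (S1) gives for $\VV T$ and $\VV M$. The map $\phi_w$ has degree $p^{\ell(w)}$. By Lemma~\ref{lem:std}(2), $\Ext_{\mathsf D}(T,M)$ therefore lies in level $0$ and is free over $R'$, of the same graded rank as $\Hom(\VV T,\VV M)$.

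It remains to prove injectivity. For this we may invert $\prod_{i<j}(y_i-y_j)^2$, whose left and right actions agree on all objects involved. Then $\phi_r$ and $p\one\oplus p\tD_r\to T_r$ become isomorphisms. So $T$ and $M$ become direct sums of shifts of the $\tD_u$ and the $\tN_w$ respectively. Now use Lemma~\ref{lem:std}(2) and $\VV\phi_w\neq0$.
\end{proof}

\section{Construction of the category}

\subsection{Bimodules for the head and the tail}
For words with $k$ zeros put $Y_\bi=A^-e(\bi)$ and $Z_\bi=e(\bi)A^+$. Let $\mathcal Y_k$ be the dg category of bounded complexes of finite sums of shifts of the $(A^-,R')$-bimodules $Y_\bi B'$, with $B'$ Bott-Samelson. Define $\mathcal Z_k$ in the same way from the $(R,A^+)$-bimodules $BZ_\bi$. If only the $Y_\bi$ or $Z_\bi$ occur, we speak of a \emph{complex of words}.

Let $\mathcal L_k$ be the dg category of finite sums of shifts of $(S,A^+)$-bimodules $N\otimes BZ_\bi$, with $N$ a free $R'$-module, equipped with $d$ of degree $t$ such that $d^2=W$. Factorizations act on $\mathcal L_k$ from the left. The proof of Lemma~\ref{lem:pert} shows that $\II L\to L$ is a homotopy equivalence for $L\in\mathcal L_k$. Let
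$$K=S\otimes\Lambda,\qquad\Lambda=\Lambda[\xi_1,\dots,\xi_k],\qquad d=\sum_r(x_r\partial_r+y_r\xi_r),$$
where $\deg\xi_r=qt^{-1}$ and $\partial_r=\partial/\partial\xi_r$. Then $KZ=K\otimes_RZ$ lies in $\mathcal L_k$ for $Z\in\mathcal Z_k$. The complex $\End_S(K)$ is the Koszul resolution of $\Bbbk$ over $S$. Hence
\begin{equation}\label{eq:K}
\Hom(KZ,KZ')\simeq\Hom(Z,Z')\otimes^L_R\Bbbk .
\end{equation}

\subsection{A bar construction}
Let $\tau$ denote the subcomplex of a morphism complex formed by the maps of negative level and the closed maps of level $0$. Let $\cT_k$ be the dg category with morphism complexes $\tau\Hom$ whose objects are the words in the $T_r$ and $\II_r$, taken up to commutation of letters which involve disjoint sets of variables. Such a class of words determines a factorization up to a canonical isomorphism, because a permutation of letters relating two representatives is unique. Thus $\cT_k$ is strictly monoidal. The external products $\cT_k\otimes\cT_l\to\cT_{k+l}$ are strictly monoidal and strictly associative. We regard $\VV$ as a dg functor on $\cT_k$ which kills maps of negative level.

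For a complex $N$ of $R'$-bimodules and $L,L'\in\mathcal L_k$, consider the normalized two-sided bar complex
$$\Theta(N;L,L')=\mathrm{Bar}\big(\Hom(\VV-,N),\ \cT_k,\ \Psi\big),\qquad\Psi(T)=\Hom(L,TL').$$
Two maps $L\to TL'$ and $L'\to T'L''$ compose to $L\to TT'L''$. Together with the Eilenberg-Zilber shuffle map, this defines an associative and unital product
\begin{equation}\label{eq:prod}
\Theta(N;L,L')\otimes\Theta(N';L',L'')\to\Theta(NN';L,L'').
\end{equation}

\begin{lem}\label{lem:yoneda}
Let $M$ be tilting or equal to $\tN_w$. Then $\VV$ and evaluation give quasi-isomorphisms
$$\Theta(\VV M;L,L')\longleftarrow\mathrm{Bar}\big(\tau\Hom(-,M),\cT_k,\Psi\big)\longrightarrow\Hom(L,ML').$$
They are linear over $R'$ acting on $M$, and compatible with tensor products of the objects $M$.
\end{lem}
\begin{proof}
Let $\cT^\circ\subset\cT_k$ be the full subcategory of the objects $\II T$. For $T\in\cT_k$, the map $\II T\to T$ induces a quasi-isomorphism of the modules which they represent on $\cT^\circ$, and a quasi-isomorphism $\Psi(\II T)\to\Psi(T)$. So $\cT_k\otimes^L_{\cT^\circ}\Psi\simeq\Psi$, and both bar complexes may be computed over $\cT^\circ$. The left map is then a quasi-isomorphism by Proposition~\ref{prop:struktur}. The same proposition allows us to omit $\tau$ everywhere. Now the right map is a quasi-isomorphism for tilting $M$ by the Yoneda lemma. It is one for $\tN_w$ because, by \eqref{eq:ses}, $\tN_w$ is an iterated extension in $\mathsf D$ of shifts of tilting objects. The last assertion holds by construction.
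\end{proof}

\subsection{The dg category $\cR$}
For $Y,Y'\in\mathcal Y_k$, the complex $\Hom_{A^-}(Y,Y')$ consists of $R'$-bimodules, the left action coming from $Y$ and the right action from $Y'$. Let $\mathcal X_k$ be the dg category whose objects are the pairs $(Y,L)$ with $Y\in\mathcal Y_k$ and $L\in\mathcal L_k$, and
$$\Hom\big((Y,L),(Y',L')\big)=\Theta\big(\Hom_{A^-}(Y,Y');L,L'\big).$$
Composition is given by \eqref{eq:prod}. The summand of bar degree $0$ at $T=\one$ gives a dg functor $\mathcal Y_k\otimes\mathcal L_k\to\mathcal X_k$. So
$$\pr{Y,Z}:=(Y,KZ)$$
respects cones and homotopy equivalences in each variable.

A word $\bi$ in $I$ has subwords $\bi^\pm$ in $I^\pm$. We set $E_\bi=\pr{Y_{\bi^-},Z_{\bi^+}}$. Let $\cR$ be the dg category whose objects are the words in $I$, with $\cR(\bi,\bj)=\Hom(E_\bi,E_\bj)$. It is the direct sum of its parts $\cR_\nu$ of weight $\nu\in\mathbb N[I]$.

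The space $\Hom(KZ_\bi,TKZ_\bj)$ is the tensor product of $\End(\Lambda)$ with the space of $R$-central elements of $T\otimes_Re(\bj)A^+e(\bi)$. Hence the external product, juxtaposition in $A^\pm$ and the shuffle map define
$$\cR(\bi,\bj)\otimes\cR(\bi',\bj')\to\cR(\bi\bi',\bj\bj').$$
The first two ingredients are associative and satisfy the interchange law with composition. The shuffle map is associative and commutative. So $\cR$ is a strict monoidal dg category.

Let $\cU_\nu$ be the category of compact objects in the derived category of right dg $\cR_\nu$-modules, and let $\cU=\bigoplus_\nu\cU_\nu$. It is monoidal under derived induction $\circ$. We identify $E_\bi$ with the module it represents, and $\cU_\nu$ with the hull of the $E_\bi$ in the derived category of $\mathcal X_k$. A module $M$ \emph{vanishes} on a word $\bu$ if $M(\bu)$ is acyclic. For complexes of words, $\pr{Y,Z}\circ\pr{Y',Z'}\cong\pr{Y\circ Y',Z\circ Z'}$. For $i\neq0$, a primitive idempotent of the nilHecke algebra $NH_a$ cuts out the divided power $E_i^{(a)}$ from $E_{i^a}$, with the usual shift.

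\subsection{The sign relation}
\begin{prop}\label{prop:sign}
For $Y\in\mathcal Y_k$ and $Z\in\mathcal Z_k$ there is a homotopy equivalence
$$\pr{Y,\nabla_rZ}\cong pt^{-1}\pr{Y\nabla'_r,Z}.$$
\end{prop}
\begin{proof}
\textbf{Step 1.} The identities of $YB'_r$ and $T_rL$ define a closed morphism $\beta:(Y,T_rL)\to(YB'_r,L)$ of bar degree $0$. We claim that it is a homotopy equivalence. Composition with $\beta$ is the natural map
$$\Theta(N;L_0,T_rL)\to\Theta(NB'_r;L_0,L),\qquad N=\Hom_{A^-}(Y_0,Y).$$
This map is defined for every bimodule $N$. If $N=\VV T$, both sides are $\Hom(L_0,TT_rL)$ by Lemma~\ref{lem:yoneda}, and the map is a quasi-isomorphism. Any $N$ has a resolution by sums of shifts of Bott-Samelson bimodules which is exact under all $\Hom(B',-)$. By adjunction, tensoring with $B_r'$ preserves this exactness. The claim follows.

\textbf{Step 2.} The composite $(Y,pL)\to(Y,T_rL)\to(YB'_r,L)$ is homotopic to the map induced by $\eta':pY\to YB'_r$. The homotopy is the element of bar degree $1$ given by $p\one\to T_r$. The cone of $\eta'$ is $pt^{-1}Y\nabla'_r$. The cone of $pL\to T_rL$ is homotopy equivalent to $\tN_rL$, since \eqref{eq:ses} splits termwise after tensoring with $L$. So $(Y,\tN_rL)\cong pt^{-1}(Y\nabla'_r,L)$.

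\textbf{Step 3.} It remains to show that $\tN_rK\cong K\otimes_R\nabla_r$. Both have underlying bimodule $\nabla_r\otimes R'\otimes\Lambda$. Write $x_j,x'_j$ for the left and right actions on $\nabla_r$, and interchange $\xi_r$ and $\xi_{r+1}$ in $\tN_rK$. The two differentials are then
$$d'=\eta+\sfb\varepsilon+\sum_j(x'_{s_r(j)}\partial_j+y_j\xi_j),\qquad d=\eta+\sum_j(x_j\partial_j+y_j\xi_j),$$
where $\sfb=y_r-y_{r+1}$. Put $g=\varepsilon(\partial_r-\partial_{r+1})$. Then
$$[d',g]=\bar\sa(\partial_r-\partial_{r+1})-\sfb\varepsilon=d-d',\qquad g^2=g[d',g]=0 .$$
Hence $d=(1-g)d'(1+g)$.
\end{proof}

\subsection{Basis theorem}
Let $Y,Y'$ be complexes of words and $N=\Hom_{A^-}(Y,Y')$. By Lemma~\ref{lem:klrflag} and (S1), the filtration of $N$ induces a finite filtration of $\Hom(\pr{Y,Z},\pr{Y',Z'})$. By Lemma~\ref{lem:yoneda}, the associated graded complex is the direct sum over $w\in\fS_k$ of
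\begin{equation}\label{eq:gr}
\Theta(N_w;KZ,KZ')\simeq N_w\otimes_{R'}\Hom(KZ,\tN_wKZ').
\end{equation}
Here $N_w$ is regarded as a complex of free left $R'$-modules. In particular $\cR$ is filtered, compatibly with both products. Let $\bar A_w^\pm(\bi,\bj)$ be the quotient of $(e(\bi^\pm)A^\pm e(\bj^\pm))_w$ by the dots on the $0$-strands.

\begin{thm}\label{thm:basis}
Any choice of reduced words gives an isomorphism
$$H\big(\gr\,\cR(\bi,\bj)\big)\cong\bigoplus_{w\in\fS_k}t^{\ell(w)}\bar A^+_w(\bi,\bj)\otimes\bar A^-_w(\bi,\bj).$$
Up to sign, these isomorphisms respect composition and juxtaposition whenever the chosen words concatenate to the reduced word chosen for the product.
\end{thm}
\begin{proof}
Let $N^+=e(\bj^+)A^+e(\bi^+)$. By duality,
$$\Hom(KZ_{\bi^+},\tN_wKZ_{\bj^+})=\Hom(\Delta_{w^{-1}},N^+)\otimes R'_w\otimes\End(\Lambda).$$
The evaluation of Lemma~\ref{lem:eval} maps this to $t^{\ell(w)}N^+_{w^{-1}}\otimes R'_w\otimes\End(\Lambda)$. It commutes with the differentials of the two copies of $K$. It kills the images of the terms $\sfb\varepsilon$, since these have no component of top Rouquier degree. So it is a chain map, and it is a quasi-isomorphism by Lemma~\ref{lem:pert}.

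The target is a direct sum of copies of $\Hom_S(K,K^w)$, indexed by an $R$-basis of $N^+_{w^{-1}}$. Here $K^w$ is $K$ with the pairs $(x_r,y_r)$ permuted. The cohomology of $\Hom_S(K,K^w)$ is spanned by the isomorphism which permutes the $\xi_r$ accordingly, and it is killed by all $x_r$ and $y_r$. The anti-involution of $A^+$ identifies $N^+_{w^{-1}}$ with $(e(\bi^+)A^+e(\bj^+))_w$. Now \eqref{eq:gr} gives the isomorphism. The maps of Lemma~\ref{lem:yoneda}, evaluation at $1\otimes\dots\otimes1$ and the permutations of the $\xi_r$ are all multiplicative, which proves the last assertion.
\end{proof}

Thus $H(\gr\,\cR(\bi,\bj))$ has a basis of the same shape as that of a KLR algebra. Its elements are the products of a monomial in the dots on even strands and a class $\psi_\sigma$, where $\sigma$ is a permutation matching $\bi$ with $\bj$. The internal degree of $\psi_\sigma$ is $-\sum i\cdot j$, summed over its crossings. Its cohomological degree has the parity of the number of crossings of two $0$-strands.

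\subsection{Shuffle lemma}
\begin{lem}\label{lem:shuffle}
Let $\bu$ be a word of weight $\nu+\nu'$. Let $(\bu',\bu'')$ run over the ways of splitting $\bu$ into two subwords of weights $\nu$ and $\nu'$.
\begin{enumerate}
\item For dg modules $M$ and $M'$ of weights $\nu$ and $\nu'$, the complex $(M\circ M')(\bu)$ is an iterated extension of shifts of the $M(\bu')\otimes M'(\bu'')$. If $\bu=\bu'\bu''$ is one of the splittings, the first step can be taken to be the natural map from the corresponding term.
\item The restriction of $E_\bu$ to $\cR_\nu\otimes\cR_{\nu'}$ is an iterated extension of the $E_{\bu'}\otimes E_{\bu''}$, each shifted by the degree of $\psi_\sigma$ for the corresponding shuffle $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the filtered left module $F(\bi,\bi')=\cR(\bu,\bi\bi')$ over $\cR_\nu\otimes\cR_{\nu'}$. A permutation factors uniquely into a shuffle and a permutation preserving the two blocks, and lengths add. The same holds on each subword. So by Theorem~\ref{thm:basis}, $H(\gr\,F)$ is free over $H(\gr(\cR_\nu\otimes\cR_{\nu'}))$ on the $\psi_\sigma$ with $\sigma$ a shuffle.

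Choose such a generator of least filtration degree $j$, taking the identity if it occurs. It lifts to a cycle because $F_{\leq j-1}$ is acyclic. The cycle defines a filtered map from a shifted representable module to $F$. The cone of this map has the same property as $F$, with one generator fewer. By induction $F$ is an iterated extension of the expected representable modules. Tensoring with $M\otimes M'$ gives (1). The same argument for right modules gives (2).
\end{proof}

\section{Isomorphism theorem}

\subsection{Statement}
Let $\mathrm{Sym}_\nu$ be the algebra of polynomials in the dots on even strands which are symmetric in each label. The category $\cR_\nu$ is linear over it. By Theorem~\ref{thm:basis}, $\Ext(M,M')$ is a finitely generated $\mathrm{Sym}_\nu$-module for $M,M'\in\cU_\nu$. So its Hilbert series is a rational function in $v,t$, which can be specialized at $t=-1$. This defines the Euler form $\chi(M,M')\in\mathbb Q(v)$, which is additive on triangles. It also follows that $\Ext^h(M,M)=0$ for $h\ll0$. Hence
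\begin{equation}\label{eq:periodic}
M\cong q^{-1}tM\quad\Longrightarrow\quad M=0 .
\end{equation}

\begin{thm}\label{thm:iso}
\begin{enumerate}
\item There is an isomorphism of algebras
$$\gamma:\f\to\mathbb Q(v)\otimes_\A K_0(\cU),\qquad\theta_i\mapsto[E_i].$$
It maps $\f_\A$ onto the image of $K_0(\cU)$.
\item Restriction preserves compact objects and induces $\mathbf r$, and $\chi(E_\bi,E_\bj)=(\theta_\bi,\theta_\bj)$.
\item If $n=1$, or if $\mathfrak g=\gl(m|n)$, then $K_0(\cU)$ is a free $\A$-module, so $K_0(\cU)\cong\f_\A$.
\end{enumerate}
\end{thm}
The main difficulty is surjectivity. The dg algebras $\cR_\nu$ have cohomology in positive and in negative degrees, so the arguments of \cite{KL09,KS17} do not apply directly. We first split off the tail, and then find new generators without positive extensions.

\subsection{Defining relations}
\begin{prop}\label{prop:inj}
We have $E_{00}=0$. The map $\gamma$ is well defined and injective, and Theorem~\ref{thm:iso}(2) holds.
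\end{prop}
\begin{proof}
If $k\leq1$, the dot on the $0$-strand is central, so every map of $A^\pm$-modules is a map of bimodules. Hence the isomorphisms of \cite{KL09,KL11} which lift the Serre relations with $i\neq0$ hold in $\cU$, up to even cohomological shifts. For $0\neq i\in I^+$ and $j\in J$ we have $E_{ij}=E_{ji}$.

Let $k=2$. Then $R^{s_1}$ is central in $A^+$. Moreover $NH_2=\End_{R^{s_1}}(R)$ is a shift of $R\otimes_{R^{s_1}}R$ as an $(R,NH_2)$-bimodule. So $\nabla_1Z_{00}\simeq q^{-1}tZ_{00}$, and similarly $Y_{00}\nabla'_1\simeq p^{-1}tY_{00}$. Proposition~\ref{prop:sign} gives $q^{-1}tE_{00}\cong E_{00}$. Thus $E_{00}=0$ by \eqref{eq:periodic}.

Now let $n\geq2$ and let $i\in I^+$ be a neighbour of $0$. Since $0\cdot i=-c$, we have $Z_{0i0}\cong Z_{0^{(2)}i}\oplus Z_{i0^{(2)}}$ as $A^+$-modules. Apply $R\otimes_{R^{s_1}}-$, and argue likewise for the tail. Up to even cohomological shifts we obtain isomorphisms of bimodules
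$$B_1Z_{0i0}\cong v^c(Z_{00i}\oplus Z_{i00}),\qquad Y_{010}B'_1\cong v^{-c}(Y_{001}\oplus Y_{100}).$$
So Proposition~\ref{prop:sign} for $Y_{010}$ and $Z_{0i0}$ gives
$$[E_{0i10}]-v^{-c}\big([E_{010i}]+[E_{i010}]\big)=-v^{-2c}[E_{0i10}]+v^{-c}\big([E_{0i01}]+[E_{10i0}]\big).$$
This is the relation \eqref{eq:quartic}. By Theorem~\ref{thm:yamane}, $\gamma$ is well defined.

Expanding $\mathbf r(\theta_\bu)$ gives the sum over splittings in Lemma~\ref{lem:shuffle}(2). Expanding $(\theta_\bi,\theta_\bj)$ gives the sum over the basis in Theorem~\ref{thm:basis}. This proves Theorem~\ref{thm:iso}(2). If $\gamma(x)=0$, then $(\theta_\bi,x)=\chi(E_\bi,\gamma(x))=0$ for all $\bi$, so $x=0$.
\end{proof}

\subsection{Root complexes}
Write $[a,b]$ for the word $(a,a+1,\dots,b)$ in $I^-$, and $\sL[a,b]$ for the one-dimensional $A^-$-module on this word. Let $\widetilde\sL_b=\Bbbk[y]$ be the module on the word $[0,b]$ on which all dots act by $y$. Let $\sX_b\in\mathcal Y_1$ be its minimal projective resolution. We recall some facts on KLR algebras of type A. The first two come from the theory of standard modules \cite{Ka14,BKM14}, for a convex order in which the roots involving $0$ stand on the right.
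\begin{itemize}
\item[(A1)] $\sX_b$ is a bounded complex of words. Its first term is $Y_{[0,b]}$, and all its other words begin with a letter in $J$. If $\bu$ has exactly one zero, then $Y_\bu$ lies in the hull of the $Y_\bt\circ\sX_b$, where $\bt$ runs over the words in $J$, possibly empty.
\item[(A2)] The perfect derived category of the KLR algebra of $J$ is the hull of the standard modules $\sM(\pi)$, indexed by Kostant partitions. They are semiorthogonal for a suitable order. They have no higher self-extensions, and $C_\pi=\End(\sM(\pi))$ is a polynomial algebra on generators of nonzero internal degree.
\item[(A3)] \cite[\S1.3, \S4.2]{KKK18} Let $z$ be the shift of the usual grading, in which a dot has degree $z^2$. If $a\leq a'\leq b'\leq b$, then $\sL[a,b]\circ\sL[a',b']$ is simple, and the renormalized $R$-matrix is an isomorphism onto $z^{\delta_{aa'}-\delta_{bb'}}\sL[a',b']\circ\sL[a,b]$. It is the specialization of a map between the products of the affinizations which commutes with both spectral parameters.
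\end{itemize}

For $\ld\in\{0,\dots,n-1\}^k$ put $\sX_\ld=\sX_{\ld_1}\circ\dots\circ\sX_{\ld_k}\in\mathcal Y_k$. We order such sequences lexicographically. For a bimodule $M$, let $\Gamma M$ be the subspace on which the left and right actions of $R'$ agree. Then $\Hom(Y_\bu,M)=e(\bu)\Gamma M$. By Lemma~\ref{lem:klrflag}, $\Gamma Y_\bi$ is spanned by the diagrams in which no two $0$-strands cross. So for complexes of words, $\Gamma(Y\circ Y')$ is filtered by the shuffles of $\Gamma Y$ and $\Gamma Y'$ which keep the zeros in order.

\begin{lem}\label{lem:root}
\begin{enumerate}
\item $\Hom(\sX_\ld,\sX_\mu)$ is acyclic if $\ld>\mu$, and has cohomology $R'$ if $\ld=\mu$.
\item If $\ld_r\geq\ld_{r+1}$, then $\sX_\ld\nabla'_r$ is homotopy equivalent to a shift of $\sX_{\ld s_r}$. If $\ld_r=\ld_{r+1}$, the shift is $p^{-1}t$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $\ld=(b,\ld')$ and $\mu=(a,\mu')$. The complexes $\Gamma\sX_\mu$ and $\Gamma\sX_{\mu'}$ are acyclic on words beginning in $J$. So by (A1) we may replace the factor $\sX_b$ of $\sX_\ld$ by $Y_{[0,b]}$. Consider a shuffle which contributes to $\Gamma\sX_\mu$ on a word $[0,b]\bu$. The first zero belongs to $\sX_a$. So do the next $b$ letters, as the word for $\sX_{\mu'}$ cannot begin in $J$. There is no such shuffle if $a<b$, and only the trivial one if $a=b$. In the latter case we get $\Bbbk[y_1]\otimes\Hom(\sX_{\ld'},\sX_{\mu'})$. Now use induction.

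(2) We may assume $k=2$ and $\ld=(b,a)$ with $b\geq a$. Put $M=\widetilde\sL_b\circ\widetilde\sL_a$ and $M'=\widetilde\sL_a\circ\widetilde\sL_b$. The terms of the complexes in $\mathcal Y_2$ are sums of shifts of the $Y_\bu$ and $Y_\bu B'_1$, and $\Hom(Y_\bu B'_1,M)=e(\bu)M$. Relative to these objects, $\sX_{(b,a)}$, $\sX_{(b,a)}B'_1$ and $\sX_{(a,b)}$ are therefore resolutions of $M$, $MB'_1$ and $M'$; for the middle one we use adjunction. By (A3) and Nakayama's lemma, $MR'_{s_1}\cong z^{1-\delta_{ab}}M'$ as bimodules. Relative resolutions are unique up to homotopy. So it suffices to show that the exact sequence
$$0\to pM\to MB'_1\to MR'_{s_1}\to0$$
stays exact under $\Gamma$.

The functor $\Gamma$ is left exact, and $\Gamma(MB'_1)\cong z^2M$ by adjunction. Thus we need only the identity of graded characters
$$\mathrm{ch}(M/\Gamma M)=z^{-1-\delta_{ab}}\,\mathrm{ch}\,\Gamma M'.$$
Both sides count the shuffles in which the zero of $[0,a]$ comes first. Remove this letter and the common factor $(1-z^2)^{-2}$. Then $\mathrm{ch}\,\Gamma M'$ becomes $\mathrm{ch}(\sL[1,a]\circ\sL[0,b])$, and $\mathrm{ch}(M/\Gamma M)$ becomes $z^{-1-\delta_{b0}}\mathrm{ch}(\sL[0,b]\circ\sL[1,a])$. The identity is clear if $a=0$, and follows from (A3) if $a>0$.
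\end{proof}

Let $\fS_\ld$ be the stabilizer of $\ld$. The next lemma lifts the antisymmetrizer of $\fS_\ld$ in the Hecke algebra.

\begin{lem}\label{lem:antisym}
Let $\ld$ be weakly decreasing and $Z,Z'\in\mathcal Z_k$. Then $\Hom(\pr{\sX_\ld,Z},\pr{\sX_\ld,Z'})$ is an iterated extension of the complexes
$$p^{-\ell(w)}\Hom(Z,\nabla_wZ')\otimes^L_R\Bbbk,\qquad w\in\fS_\ld .$$
\end{lem}
\begin{proof}
Let $N=\Hom_{A^-}(\sX_\ld,\sX_\ld)$. Lemma~\ref{lem:eval} and duality give
$$t^{\ell(w)}N_w\simeq\Hom(\sX_\ld,\sX_\ld\nabla'_{w^{-1}}).$$
Since $\ld$ is weakly decreasing, Lemma~\ref{lem:root}(2) applies at each step of a reduced word. By Lemma~\ref{lem:root}(1), $N_w$ is acyclic for $w\notin\fS_\ld$, and $N_w\simeq p^{-\ell(w)}R'$ for $w\in\fS_\ld$. Now use \eqref{eq:gr}, Step~3 of Proposition~\ref{prop:sign}, and \eqref{eq:K}.
\end{proof}

\subsection{Splitting off the tail}
Put $X_b=\pr{\sX_b,Z_0}\in\cU$. By \eqref{eq:gr} its cohomology is one-dimensional and lies on the word $[0,b]$. A \emph{monomial} $\bw$ is a sequence in the letters $E_i$ $(0\neq i\in I^+)$ and $X_0,\dots,X_{n-1}$. We identify it with a pair $(\mu,\bi)$, so that the product of its letters is $P_\bw=\pr{\sX_\mu,Z_\bi}$. Let $\cV$ be the hull of the $P_\bw$. Let $\cJ$ be the hull of the $E_\bu$ with $\bu$ beginning in $J$.

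\begin{lem}\label{lem:tail}
\begin{enumerate}
\item $\cU$ is the hull of the $E_\bt\circ V$, where $\bt$ is a word in $J$ and $V\in\cV$. The functor $\cV\to\cU/\cJ$ is an equivalence.
\item $\cU_\nu$ has a semiorthogonal decomposition into the hulls of $\sM(\pi)\circ\cV_{\nu-|\pi|}$. Each of these is the category of compact modules over the dg category $C_\pi\otimes\cV_{\nu-|\pi|}$.
\item Modulo torsion, $K_0(\cU)$ is spanned by the classes $[\sM(\pi)\circ V]$ with $V\in\cV$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By induction on the length of a word, it suffices to show that $E_i\circ E_\bt\circ V$ lies in this hull. This is clear for $i\in J$. For $0\neq i\in I^+$ the first two factors commute. For $i=0$ use (A1). By Lemma~\ref{lem:shuffle}, objects of $\cV$ vanish on words beginning in $J$. So $\Ext(\cJ,\cV)=0$, which gives the equivalence.

(2) Evaluate $\sM(\pi)\circ V$ on a word $\bt\bu$, where $\bt$ is a word in $J$. In a contributing shuffle no letter of $\bt$ belongs to $V$. So the result is acyclic unless $|\bt|\leq|\pi|$, and it is $\sM(\pi)(\bt)\otimes V(\bu)$ if $|\bt|=|\pi|$. Now use (1) and (A2).

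(3) Let $M$ be a compact $C_\pi\otimes\cV_{\nu-|\pi|}$-module. Then $V=\Bbbk\otimes^L_{C_\pi}M$ lies in $\cV$. Tensoring either $M$ or $C_\pi\otimes V$ with the Koszul resolution of $\Bbbk$ over $C_\pi$ gives $\Bbbk\otimes V$. On $K_0$ this operation is multiplication by a nonzero element of $\A$. So $[M]-[C_\pi\otimes V]$ is torsion.
\end{proof}

For a word $\ba$, let $\cJ(\ba)$ be the hull of $\cJ$ and all $E_{\ba\bu}$. It is understood that $\cJ([0,n])=\cJ$. Let $0\neq i\in I^+$. By Lemma~\ref{lem:tail}(1) and (A1), the image of $\cJ(i^a)$ in $\cV$ is the hull of the monomials beginning with $E_i^a$. The image of $\cJ([0,b])$ is the hull of those beginning with some $X_{b'}$, $b'\geq b$.

\begin{lem}\label{lem:first}
Let $(F,\ba',\ba'',H)$ be either $(E_{i^a},\,i,\,i^{a+1},\,NH_a)$ or $(X_b,\,[0,b],\,[0,b+1],\,\Bbbk)$. Then $F\circ-$ induces a functor $G:\cU/\cJ(\ba')\to\cU/\cJ(\ba'')$, and
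$$H\otimes\Ext(M,M')\xrightarrow{\ \sim\ }\Ext(GM,GM').$$
\end{lem}
\begin{proof}
We first show that $F\circ\cJ(\ba')\subset\cJ(\ba'')$. This is clear in the first case. In the second we may replace $X_b$ by $E_{[0,b]}$. By (A1), $E_{[0,b]j}\in\cJ$ for $j\in J$ different from $b+1$. So it suffices to prove $E_{[0,b][0,b]}\in\cJ$.

For $b=0$ this object is zero. For $b>0$ put $j=b-1$, and write words for objects. We have $[0,b][0,b]\cong[0,j][0,j-1]\,bjb$. By the Serre isomorphism this lies in the hull of
$$[0,j][0,j]\,bb\qquad\text{and}\qquad[0,j][0,j-1]\,bbj\cong[0,j-1]\,jbb\,[0,j].$$
The first word lies in $\cJ$ by induction. By the Serre isomorphism again, the second lies in the hull of $[0,j-1]\,bjb\,[0,j]$. This is in $\cJ$, because $b$ commutes with $[0,j-1]$.

Now let $M'\to M''$ be the Bousfield localization of $M'$ in the derived category of all modules. So $M''$ is right orthogonal to $\cJ(\ba')$, and the fibre lies in the localizing subcategory generated by $\cJ(\ba')$. Morphisms to $M'$ in the quotient are the morphisms to $M''$ \cite{Ne92}. We claim that $F\circ M''$ is right orthogonal to $\cJ(\ba'')$, and that
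\begin{equation}\label{eq:first}
\Ext(F\circ E_\bu,F\circ M'')=H\otimes\Ext(E_\bu,M'').
\end{equation}
Then $F\circ M''$ is the localization of $F\circ M'$, and the lemma follows.

Both factors vanish on words beginning in $J$, hence so does $F\circ M''$. Put $\ba=i^a$ or $\ba=[0,b]$ respectively. The left side of \eqref{eq:first} is then the cohomology of $(F\circ M'')(\ba\bu)$. We apply Lemma~\ref{lem:shuffle}. In the first case no letter of $\ba$ can belong to $M''$. In the second case, suppose that the first zero belongs to $M''$. Then all of $\ba$ does, since the word of $X_b$ begins with $0$; but $M''$ vanishes on such words. So the first zero belongs to $X_b$. Then all of $\ba$ does, since the word of $M''$ cannot begin in $J$. In both cases only the trivial shuffle contributes, which proves \eqref{eq:first}. Taking $\bu$ to begin with $i$, respectively $b+1$, proves the orthogonality.
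\end{proof}

\subsection{Generators without positive extensions}
Fix a total order on the letters with $X_0<\dots<X_{n-1}$. Compare two monomials of the same weight at the first place where they differ. If the preceding letter is some $E_i$ and one of them repeats it, that one is the larger. Otherwise use the order of the letters. This is a total order, and $(\mu,\bi)<(\mu',\bi)$ whenever $\mu<\mu'$.

Given $\bw=(\mu,\bi)$, write $\mu=\ld w$ with $\ld$ weakly decreasing and $w$ of minimal length. Note that $\ld$ depends only on the weight of $\bw$. Put
$$Q_\bw=\pr{\sX_\ld,B_wZ_\bi}.$$

\begin{lem}\label{lem:silting}
\begin{enumerate}
\item $Q_\bw$ is an iterated extension of one shift of $P_\bw$ and of shifts of objects $P_{(\mu',\bi)}$ with $\mu'>\mu$.
\item $\Ext^h(Q_\bw,Q_{\bw'})=0$ for $h>0$. The internal grading of $\Ext^0(Q_\bw,Q_{\bw'})$ is bounded below and has finite-dimensional pieces.
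\end{enumerate}
\end{lem}
\begin{proof}
(1) Both $B_r$ and $\nabla_r\nabla_r$ are iterated extensions of shifts of $R$ and $\nabla_r$, and $\nabla_r$ occurs once in $B_r$. So $B_w$ is an iterated extension of one shift of $\nabla_w$ and of shifts of $\nabla_u$ with $u<w$. By Proposition~\ref{prop:sign} and Lemma~\ref{lem:root}(2), $\pr{\sX_\ld,\nabla_uZ_\bi}$ is a shift of $P_{(\ld u,\bi)}$. Since $w$ is minimal in its coset, $u<w$ implies $\ld u>\ld w$.

(2) Take $Z,Z'$ in Lemma~\ref{lem:antisym} to be single bimodules in cohomological degree $0$. The term indexed by $u\in\fS_\ld$ then lies in cohomological degrees $\leq\ell(u)-2\ell(u)$. So $\Ext^h=0$ for $h>0$, and $\Ext^0$ is a quotient of $\Hom(Z,Z')$.
\end{proof}

We use the following results of Bondarko \cite[4.3.2, 5.3.1, 8.1.1]{Bo10}. Let an idempotent complete triangulated category be generated, as a thick subcategory, by a class $\mathcal Q$ without positive extensions. Then its Grothendieck group is the split Grothendieck group of the category $\mathrm{add}\,\mathcal Q$ of summands of finite sums. In the Verdier quotient by the thick subcategory generated by $\mathcal Q_0\subset\mathcal Q$, the morphisms between objects of $\mathcal Q$ are the original ones modulo those which factor through $\mathrm{add}\,\mathcal Q_0$.

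By Lemma~\ref{lem:silting} this applies to $\cV_\nu$ and the internal shifts of the $Q_\bw$. Call a set of monomials \emph{saturated} if it is closed under increasing $\mu$ with $\bi$ fixed. For such a set, the $P_\bw$ and the $Q_\bw$ have the same hull. The sets describing $\cJ(i^a)$ and $\cJ([0,b])$ are saturated, and so is the set of monomials larger than $\bw$. Let $\cV_{>\bw}$ be the hull of the latter, and put
$$\mathsf H_\bw=\Ext^0_{\cV/\cV_{>\bw}}(P_\bw,P_\bw).$$
Let $NH_\bw$ be the tensor product of the algebras $NH_a$ over the maximal runs $E_i^a$ in $\bw$. The next proof is a derived version of the crystal argument of \cite[\S3.2]{KL09}.

\begin{prop}\label{prop:V}
The natural map $NH_\bw\to\mathsf H_\bw$ is surjective. The group $K_0(\cV)$ has an $\A$-basis consisting of products of the $[E_i^{(a)}]$ and $[X_b]$.
\end{prop}
\begin{proof}
We use induction on the length of $\bw$. Let $F$ be its first maximal run $E_i^a$, or its first letter $X_b$, and let $\bw'$ be the rest. Let $G:\mathcal C'\to\mathcal C$ be the functor of Lemma~\ref{lem:first}. The monomials killed in $\mathcal C$ are larger than $\bw$. Moreover $F$ followed by a monomial larger than $\bw'$ is larger than $\bw$. So $G$ induces a functor
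$$\bar G:\mathcal C'/\cV_{>\bw'}\to\cV/\cV_{>\bw}.$$

We claim that $Q_\bw\cong GQ'$ in $\mathcal C$, for an object $Q'$ which is a shift of $P_{\bw'}$ modulo $\cV_{>\bw'}$. If $F=E_{i^a}$, take $Q'=Q_{\bw'}$. Indeed, adding strands $i$ on the left is an operation on right $A^+$-modules. It commutes with all left actions, and so it extends to $\mathcal X_k$. If $F=X_b$, each factor in Lemma~\ref{lem:silting}(1) is either zero in $\mathcal C$ or a shift of $GP_{\bw''}$ with $\bw''\geq\bw'$. The case $\bw''=\bw'$ occurs once. Since $G$ is fully faithful in this case, the claim follows.

By Bondarko's result, $\Ext^0_\cV(Q_\bw,Q_\bw)\to\mathsf H_\bw$ is surjective. It factors through $\Ext^0_{\mathcal C}(GQ',GQ')=H\otimes\Ext^0_{\mathcal C'}(Q',Q')$. Hence $\bar G$ gives a surjection
$$H\otimes\Ext^0_{\mathcal C'/\cV_{>\bw'}}(P_{\bw'},P_{\bw'})\to\mathsf H_\bw .$$
By the same result the second factor is a quotient of $\mathsf H_{\bw'}$. This proves the first assertion.

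It follows that $\mathsf H_\bw$ is zero or a matrix algebra over a connected graded algebra. The category $\mathrm{add}\,\mathcal Q$ is Krull-Schmidt by Lemma~\ref{lem:silting}(2), and $v$ acts freely on its indecomposable objects. So, up to shift, $Q_\bw$ has at most one indecomposable summand which does not occur for larger monomials. If there is one, it is isomorphic modulo $\cV_{>\bw}$ to a shift of the product obtained from $P_\bw$ by replacing each maximal run $E_i^a$ by $E_i^{(a)}$. These products, for $\mathsf H_\bw\neq0$, are thus related to the basis of indecomposable objects by a triangular matrix with units on the diagonal.
\end{proof}

\subsection{Proof of the isomorphism theorem}
\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Proposition~\ref{prop:inj} gives (2) and the injectivity of $\gamma$. Clearly $\gamma(\f_\A)$ lies in the image of $K_0(\cU)$. Conversely, by Lemma~\ref{lem:tail}(3) and Proposition~\ref{prop:V}, this image is spanned by products of the $[\sM(\pi)]$, $[E_i^{(a)}]$ and $[X_b]$. The classes $[X_b]$ lie in $\gamma(\f_\A)$ by (A1). So do the $[\sM(\pi)]$, by the categorification theorem of \cite{KL09} for $J$. This proves (1). If $n=1$, then $\cU=\cV$ and (3) is Proposition~\ref{prop:V}. The case of $\gl(m|n)$ is Theorem~\ref{thm:gl} below.
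\end{proof}

\section{Standard objects for $\gl(m|n)$}

\subsection{Even-odd trivial intersection property}
Let $\mathfrak g=\gl(m|n)$. Now the head is also of type A. So we have root complexes $\sZ_a\in\mathcal Z_1$ for $0\leq a<m$, and their products $\sZ_\kappa\in\mathcal Z_k$. The mirror image of Lemma~\ref{lem:root} holds for them, with $q$ in place of $p$. The $mn$ objects $\pr{\sX_b,\sZ_a}$ correspond to the odd positive roots. Let $\mathcal W$ be the hull of their products $\pr{\sX_\ld,\sZ_\kappa}$. Call $(\ld,\kappa)$ \emph{admissible} if the pairs $(\ld_r,\kappa_r)$ decrease strictly in the lexicographic order.

\begin{prop}\label{prop:W}
In each weight, the objects $\pr{\sX_\ld,\sZ_\kappa}$ with $(\ld,\kappa)$ admissible form a full exceptional collection of $\mathcal W$.
\end{prop}
\begin{proof}
The hull of the $\sZ_\kappa$ is stable under $\nabla_r$. This follows from Lemma~\ref{lem:root}(2), since $\nabla_r\nabla_r$ lies in the hull of $R$ and $\nabla_r$. So by Proposition~\ref{prop:sign}, $\mathcal W$ is generated by the objects with $\ld$ weakly decreasing.

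Suppose $\ld_r=\ld_{r+1}$. Then Proposition~\ref{prop:sign} and Lemma~\ref{lem:root}(2) give
$$\pr{\sX_\ld,\nabla_r\sZ_\kappa}\cong\pr{\sX_\ld,\sZ_\kappa}.$$
If $\kappa_r>\kappa_{r+1}$, this shows that interchanging the two entries only shifts the object. If $\kappa_r=\kappa_{r+1}$, the left side is $q^{-1}t\pr{\sX_\ld,\sZ_\kappa}$, so the object is zero by \eqref{eq:periodic}. Hence the admissible pairs generate $\mathcal W$.

Let $(\ld,\kappa)$ and $(\ld,\kappa')$ be admissible and let $w\in\fS_\ld$. Then $\nabla_w\sZ_{\kappa'}$ is a shift of $\sZ_{w\kappa'}$, and $w\kappa'<\kappa'$ unless $w=1$. By Lemmas~\ref{lem:antisym} and~\ref{lem:root}(1), $\Ext(\pr{\sX_\ld,\sZ_\kappa},\pr{\sX_\ld,\sZ_{\kappa'}})$ is zero if $\kappa>\kappa'$, and is $\Bbbk$ if $\kappa=\kappa'$.
\end{proof}

Thus, for $\ld$ weakly decreasing, $\pr{\sX_\ld,\sZ_\kappa}$ is nonzero exactly when $\fS_\ld\cap\fS_\kappa=\{1\}$. This is the categorical form of the even-odd trivial intersection property of \cite{DR11,CL22}.

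\subsection{Standard basis}
Let $\Xi^+_{m|n}$ be the set of strictly upper triangular matrices $A=(a_{ij})$ of size $m+n$ over $\mathbb N$ with $a_{ij}\leq1$ whenever $i\leq m<j$. We read $a_{ij}$ as the multiplicity of a positive root. The two diagonal blocks of $A$ give a Kostant partition $\pi$ for $I\setminus\{0\}$, to which (A2) applies. The remaining block gives a set of odd roots, and hence an admissible pair $(\ld,\kappa)$. Put
$$\sM(A)=\sM(\pi)\circ\pr{\sX_\ld,\sZ_\kappa}.$$

\begin{thm}\label{thm:gl}
Each $\cU_\nu$ has a semiorthogonal decomposition into the hulls of the objects $\sM(A)$ of weight $\nu$. The hull of $\sM(A)$ is the category of compact dg modules over the polynomial algebra $C_\pi$. The classes $[\sM(A)]$, $A\in\Xi^+_{m|n}$, form an $\A$-basis of $K_0(\cU)$, and $K_0(\cU)\cong\f_\A$.
\end{thm}
\begin{proof}
By \eqref{eq:gr}, $\pr{\sX_b,\sZ_a}$ vanishes on words which do not begin with $0$. By (A1) for the head and the tail, every word with exactly one zero lies in the hull of the $E_\bt\circ\pr{\sX_b,\sZ_a}$, where $\bt$ is a word in $I\setminus\{0\}$. So the proof of Lemma~\ref{lem:tail}(1),(2) applies with $I\setminus\{0\}$ and $\mathcal W$ in place of $J$ and $\cV$. Together with Proposition~\ref{prop:W}, this gives the first two assertions.

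The cohomology of a compact dg $C_\pi$-module is finitely generated, so it has a finite free resolution. By induction on the length of the resolution, the module is an iterated extension of shifts of $C_\pi$. So the Grothendieck group of the hull of $\sM(A)$ is generated by $[\sM(A)]$. It is free, as one sees by applying $\Bbbk\otimes^L_{C_\pi}-$. Hence $K_0(\cU)$ is free on the $[\sM(A)]$. The last assertion now follows from Theorem~\ref{thm:iso}(1).
\end{proof}

\end{document}
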